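\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cF}{\mathcal{F}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Undecidability of state conversion under thermal operations]{Factorizable maps and the undecidability of state conversion under thermal operations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that no algorithm decides whether one state of a finite quantum system can be converted into another by a thermal operation. This remains true under the promise that the conversion is either exact or fails by a universal constant in trace norm, and also when incoherent catalysts and a small amount of work are allowed. Consequently, thermal operations admit no complete computable family of second laws, and the size of the heat bath has no computable bound. The proof rests on a link between the coherences that a finite bath can produce and the Connes embedding problem.
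\end{abstract}

\maketitle

\section{Introduction}

Thermal operations (introduced by D. Janzing et al.\ in \cite{Ja}) model what can be done to a small quantum system without spending work. One attaches a finite heat bath in its Gibbs state, applies a unitary which conserves the total energy, and discards the bath. The basic problem of the theory is to determine when a state $\rho$ can be converted into a state $\sigma$. For states commuting with the Hamiltonian, M. Horodecki and J. Oppenheim \cite{HO} gave the answer as a finite list of inequalities. For states with coherence between energy levels the problem has remained open (see the survey \cite{Lo}). Necessary conditions, known as second laws, were found in \cite{Br}, \cite{LJR} and \cite{CSHO}, and the last paper settles the case of a qubit. G. Gour et al.\ \cite{Go} showed that conversion by the larger class of time-covariant Gibbs-preserving channels is decided by a semidefinite program, and found a complete family of monotones for that class. However, Y. Ding, F. Ding and X. Hu \cite{DDH} exhibited a conversion in the larger class which thermal operations cannot approximate. Free energy becomes sufficient once one allows a catalyst which may end up correlated with the system. This was shown by M. M\"uller \cite{Mu} for incoherent states, and by N. Shiraishi and R. Takagi \cite{ST} for suitably coherent initial states, using coherent catalysts.

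U. Haagerup and M. Musat proved in \cite[Theorem 3.6]{HM2} that a unital channel is a limit of channels implemented with a finite maximally mixed ancilla exactly when it factorizes through a von Neumann algebra embeddable in an ultrapower of the hyperfinite II$_1$-factor. Using the unitary moment matrices of K. Dykema and K. Juschenko \cite{DJ}, they also showed that Schur multipliers suffice to detect the Connes embedding problem in this way (cf.\ \cite[Theorem 3.7]{HM2}). A heat bath is maximally mixed on each of its energy levels, and this lets us carry their idea over to thermodynamics. Factorizable maps have appeared before in the comparison of classes of noisy and thermal \emph{channels}, see \cite{SM} and \cite{Li}. The additional point here is that time covariance allows a single pair of \emph{states} to do the job of a whole channel.

Our main result, Theorem \ref{thm:main}, is that the conversion problem has no algorithmic solution. Let $\cT_H(\rho)$ be the set of states obtainable from $\rho$ by thermal operations, for a system with Hamiltonian $H$. We show that there is a universal constant $c>0$ such that no algorithm, given the Gibbs state and two states $\rho,\sigma$, all with entries in $\mathbb{Q}(i)$, can distinguish between the cases
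\begin{equation}\label{eq:gap}
\sigma\in\cT_H(\rho)\qquad\text{and}\qquad \|\sigma'-\sigma\|_1>c\ \text{ for all }\sigma'\in\cT_H(\rho).
\end{equation}
In the second case the conversion still fails if one adds any incoherent catalyst, even a correlated one, or any incoherent battery which loses at most $c\,k_BT$ of free energy. It follows that the results of \cite{HO} and \cite{Go} have no computable analogue for thermal operations on coherent states, and that the gap found in \cite{DDH} occurs, with size at least $c$, for \emph{every} decidable relaxation.

The source of undecidability is the theorem $\mathrm{MIP}^*=\mathrm{RE}$ of Z. Ji, A. Natarajan, T. Vidick, J. Wright and H. Yuen \cite{MIP}, in the form obtained by E. Culf and K. Mastel \cite{CM} for graph colouring. It has been applied to a restricted zero-error capacity in \cite{BMZ}. Undecidability for resource theories generated by finitely many channels was proved by other means in \cite{SS}; that result does not cover thermal operations.

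In Section 2 we relate thermal operations to unitary moments. Section 3 shows that catalysts and batteries give nothing essentially new, as long as the populations are thermal and little work is spent. In Section 4 we attach a pair of states to each graph, and prove estimates which do not depend on the size of the graph. The main theorem and its consequences are proved in Section 5.

Throughout the paper, the inverse temperature $\beta=1/(k_BT)\in(0,\infty)$ is fixed, logarithms are natural, and $D$ is the relative entropy. Hilbert spaces are finite dimensional unless stated otherwise. A \emph{tracial algebra} is a finite dimensional $C^*$-algebra $N$ with a faithful tracial state $\tau$, and we set $\|x\|_2=\tau(x^*x)^{1/2}$. We write $\|\cdot\|_1$ and $\|\cdot\|_{\HS}$ for the unnormalized trace and Hilbert--Schmidt norms, and $\circ$ for the entrywise product of matrices.

\section{Thermal operations and matrices of unitary moments}

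We first fix the definitions. Let $H=\mathrm{diag}(E_1,\dots,E_n)$ be a Hamiltonian on $\C^n$, with Gibbs state $\gamma=e^{-\beta H}/\Tr(e^{-\beta H})$. The Gibbs state of any other system $R$, with Hamiltonian $H_R$, is denoted by $\gamma_R$.

\begin{defi}
A {\bf thermal operation} is a map of the form
\[ x\mapsto \Tr_R\big(U(x\otimes\gamma_R)U^*\big),\qquad x\in M_n(\C), \]
where $R$ is any finite system and $U$ is a unitary commuting with $H\otimes1+1\otimes H_R$. We say that $H$ is {\bf non-resonant} if the differences $E_j-E_k$, $j\neq k$, are non-zero and pairwise distinct.
\end{defi}

The condition on $U$ says exactly that $U$ commutes with $\gamma\otimes\gamma_R$. Hence $\cT_H(\rho)$ depends only on $\gamma$ and $\rho$.

Let $\cK_n$ be the set of matrices $(\tau(u_ju_k^*))_{1\le j,k\le n}$, where $u_1,\dots,u_n$ are unitaries in some tracial algebra. Taking direct sums shows that $\cK_n$ is convex. Its closure is the set $\cF_n$ of \cite{DJ}. The first part of the next lemma uses a device from the proof of \cite[Theorem 2.4]{HM2}.

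\begin{lemma}\label{lem:K}
The following hold:
\begin{enumerate}
\item If $x_1,\dots,x_n$ are contractions in a tracial algebra, then there is $B\in\cK_n$ with $B_{jk}=\tau(x_jx_k^*)$ for all $j\ne k$.
\item If $B\in\cF_n$ and $0<\eta\le1$, then $(1-\eta)B+\eta1_n\in\cK_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1). Write $x_j=(v_j^++v_j^-)/2$ with unitaries $v_j^\pm$. In the algebra of $N$-valued functions on $\{+,-\}^n$, with the uniform measure, take the unitaries $u_j(\epsilon)=v_j^{\epsilon_j}$.

(2). Apply (1) to scalars, only two of which are non-zero, and take convex combinations. This shows that $\cK_n$ contains all self-adjoint matrices with unit diagonal which are close enough to $1_n$. For $B'\in\cK_n$ close to $B$ we therefore have
\[ (1-\eta)B+\eta1_n=(1-\eta)B'+\eta\Big(1_n+\frac{1-\eta}{\eta}(B-B')\Big)\in\cK_n. \qedhere\]
\end{proof}

The following observation goes back to \cite{CSHO}. We need it for environments which are not in a Gibbs state, so we include the proof.

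\begin{lemma}\label{lem:damp}
Let $H$ be non-resonant, and let $\varphi$ be a state of an environment which commutes with its Hamiltonian $H'$. Let $U=\sum_{j,k}e_{jk}\otimes U_{jk}$ be a unitary commuting with $H\otimes1+1\otimes H'$. Then the contractions $u_j=U_{jj}$ commute with $H'$, and the state $\sigma'=(\mathrm{id}\otimes\Tr)(U(\rho\otimes\varphi)U^*)$ satisfies
\begin{equation}\label{eq:C}
\sigma'_{jk}=C_{jk}\,\rho_{jk}\quad(j\neq k),\qquad\text{where}\quad C_{jk}=\Tr(u_j\varphi u_k^*).
\end{equation}
\end{lemma}

\begin{proof}
Conservation of energy means that $[H',U_{jl}]=(E_l-E_j)U_{jl}$. We have
\[ \sigma'_{jk}=\sum_{l,m}\rho_{lm}\Tr(U_{jl}\varphi U_{km}^*), \]
and $X=U_{jl}\varphi U_{km}^*$ satisfies $[H',X]=((E_l-E_m)-(E_j-E_k))X$. Commutators have trace zero, so $\Tr(X)=0$ unless $E_l-E_m=E_j-E_k$. For $j\ne k$ this forces $(l,m)=(j,k)$.
\end{proof}

\begin{theorem}\label{thm:F}
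Let $\rho$ be a state on $\C^n$, and let $B$ be a self-adjoint matrix with unit diagonal.
\begin{enumerate}
\item If $B\in\cK_n$, then $B\circ\rho\in\cT_H(\rho)$.
\item If $H$ is non-resonant and $\rho$ has no zero entry, then $B\circ\rho$ lies in the closure of $\cT_H(\rho)$ if and only if $B\in\cF_n$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1). Let $B_{jk}=\tau(u_ju_k^*)$ with unitaries $u_j\in N=\bigoplus_rM_{d_r}(\C)$, and let $N$ act on $R=\bigoplus_r\C^{d_r}$. Then $\tau=\Tr(\gamma_R\,\cdot\,)$ for an invertible state $\gamma_R$ in the centre of $N$. Put $H_R=-\beta^{-1}\log\gamma_R$. The unitary $U=\sum_je_{jj}\otimes u_j$ conserves the energy, and the associated thermal operation is $x\mapsto B\circ x$.

(2). The ``if'' part follows from (1). Conversely, consider any thermal operation. The functional $\tau=\Tr(\gamma_R\,\cdot\,)$ is a faithful trace on the commutant of $H_R$. By Lemma \ref{lem:damp}, the off-diagonal entries of $\rho$ are multiplied by the numbers $\tau(u_ju_k^*)$, where the $u_j$ are contractions in this commutant. By Lemma \ref{lem:K} (1) these are the off-diagonal entries of a matrix in $\cK_n$. Now divide by $\rho_{jk}$ and pass to the limit.
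\end{proof}

\begin{rem}
By \cite{DJ}, the Connes embedding problem has a positive answer if and only if the sets $\cF_n$ contain the moment matrices of unitaries in all tracial von Neumann algebras. The answer is negative \cite{MIP}. Thus an infinite bath in a tracial state can perform a conversion which finite baths cannot approximate.
\end{rem}

\section{Catalysts, batteries and almost tracial environments}

We now enlarge the class of allowed processes. The environment is then no longer tracial, and the aim of this section is to replace it by one which is.

\begin{defi}
An {\bf assisted process} consists of a bath $R$ in its Gibbs state, a finite system $K$ in a state $\omega$ commuting with $H_K$, and a unitary $U$ on $\C^n\otimes K\otimes R$ commuting with the total Hamiltonian. Let $\sigma'$ and $\omega'$ be the marginals of $U(\rho\otimes\omega\otimes\gamma_R)U^*$ on $\C^n$ and on $K$, and let $\bar\omega'$ be the time average of $\omega'$ under $H_K$. We call $\sigma'$ the {\bf output} of the process, and
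\[ w=D(\omega\|\gamma_K)-D(\bar\omega'\|\gamma_K) \]
the {\bf work} spent.
\end{defi}

Thus $w$ is the loss of free energy of $K$, in units of $k_BT$. Coherence deposited in $K$ is not credited, since thermal operations cannot turn it into work (cf.\ \cite{LJR}). Thermal operations are the assisted processes with $K=\C$. If $\omega'=\omega$, then $K$ is an incoherent catalyst and $w=0$, whatever correlations have been created.

The next proof combines an entropy production identity, of the kind used in \cite{RW}, with the joint distribution trick of Connes \cite{Co}. The latter was used in a similar way for nonlocal games by Vidick \cite{Vi}.

\begin{prop}\label{prop:trace}
Let $H$ be non-resonant, and let $\rho$ be a state whose diagonal is $\gamma$. Consider an assisted process which spends work $w$ on $\rho$, and let $C$ be the matrix in \eqref{eq:C}, with $\varphi=\omega\otimes\gamma_R$. Then there exist contractions $x_1,\dots,x_n$ in a tracial algebra, and numbers $Z\ge1$ and $\kappa_1,\dots,\kappa_n\ge0$, such that for all $j,k$:
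\begin{enumerate}
\item $\sum_l\gamma_l\kappa_l^2\le w$,
\item $|C_{jk}-Z\tau(x_jx_k^*)|\le\kappa_j+\kappa_k$,
\item $Z|\tau(x_jx_k^*)|\le2-Z$.
\end{enumerate}
\end{prop}

\begin{proof}
Put $\varphi'=\bar\omega'\otimes\gamma_R$ and $\Theta=U(\gamma\otimes\varphi)U^*$. Since $U$ conserves the energy and $\varphi$ is stationary, the map $\rho\mapsto\omega'$ commutes with time evolution. The time average of $\rho$ is $\gamma$, so the marginal of $\Theta$ on $K$ is $\bar\omega'$. As $U$ commutes with $\gamma\otimes\gamma_K\otimes\gamma_R$, we get
\[ D(\omega\|\gamma_K)=D(\Theta\|\gamma\otimes\gamma_K\otimes\gamma_R)=D(\Theta\|\gamma\otimes\varphi')+D(\bar\omega'\|\gamma_K). \]
Hence $w=D(\Theta\|\gamma\otimes\varphi')$. For any two states,
\[ D(\alpha\|\alpha')\ge-2\log\Tr(\alpha^{1/2}\alpha'^{1/2})\ge\|\alpha^{1/2}-\alpha'^{1/2}\|_{\HS}^2 . \]
It follows that $\|U(\gamma\otimes\varphi)^{1/2}-(\gamma\otimes\varphi')^{1/2}U\|_{\HS}^2\le w$. Keeping only the diagonal blocks, we obtain (1) with
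\[ \kappa_j=\|u_j\varphi^{1/2}-\varphi'^{1/2}u_j\|_{\HS}. \]

For $t>0$, let $q_t$ and $q_t'$ be the spectral projections of $\varphi$ and $\varphi'$ for the interval $(t,\infty)$, and let $r_t,r_t'$ be their ranks. Then $\int q_t\,dt=\varphi$ and $\int r_t\,dt=\int r'_t\,dt=1$. Let $\ell_b$ and $\ell_a'$ be the eigenvalues of $\varphi$ and $\varphi'$, and write $u_j$ as a matrix from an eigenbasis of $\varphi$ to one of $\varphi'$. Since $(\ell-\ell')_+\le2\sqrt\ell\,|\sqrt\ell-\sqrt{\ell'}|$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:leak}
\int_0^\infty\|(1-q_t')u_jq_t\|_{\HS}^2\,dt=\sum_{a,b}|(u_j)_{ab}|^2(\ell_b-\ell'_a)_+\le2\kappa_j\|u_j\varphi^{1/2}\|_{\HS}\le2\kappa_j .
\end{equation}

Set $d_t=\max(r_t,r'_t)$. Embed the ranges of $q_t$ and $q'_t$ isometrically in $\C^{d_t}$, and view $x_j(t)=q_t'u_jq_t$ as a contraction in $M_{d_t}(\C)$. There are finitely many intervals on which the pair $(q_t,q'_t)$ is constant and $d_t>0$, and we use the same embeddings throughout each of them. The functions $x_j$ thus belong to a finite direct sum of matrix algebras, which has the faithful tracial state
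\[ \tau(x)=\frac1Z\int\Tr(x(t))\,dt,\qquad Z=\int d_t\,dt\ge1 . \]
We have
\[ C_{jk}-Z\tau(x_jx_k^*)=\int\Tr\big((1-q'_t)u_jq_tu_k^*\big)\,dt . \]
By \eqref{eq:leak} and Cauchy--Schwarz, the right-hand side has modulus at most $2\sqrt{\kappa_j\kappa_k}\le\kappa_j+\kappa_k$. This proves (2). Finally, $x_j(t)$ has rank at most $\min(r_t,r'_t)$, so $Z|\tau(x_jx_k^*)|\le\int\min(r_t,r_t')\,dt=2-Z$, which is (3).
\end{proof}

\section{A pair of states attached to a graph}

Let $\Gamma$ be a finite graph with $m$ edges, without loops or isolated vertices. Multiple edges are allowed. A \emph{colouring} of $\Gamma$ in a tracial algebra assigns to each vertex $v$ three projections $P^v_1,P^v_2,P^v_3$ with sum $1$. Put
\[ \delta(\Gamma)=\inf\ \frac1m\sum_{\text{edges }vv'}\ \sum_{a=1}^3\tau(P^v_aP^{v'}_a)\in[0,1], \]
where the infimum runs over all colourings in all tracial algebras. Doubling all edges does not change $\delta(\Gamma)$, so we assume that every vertex lies on at least two edges.

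We introduce formal \emph{variables} $e$, $s_{v,a}$ and $y_{v,a}$, for each vertex $v$ and colour $a$. A colouring turns them into the unitaries
\begin{equation}\label{eq:subst}
e=1,\qquad s_{v,a}=2P^v_a-1,\qquad y_{v,a}=P^v_a+i(1-P^v_a).
\end{equation}
Encoding a projection by two unitaries in this manner is an idea taken from \cite{MR}. To an edge $f=vv'$ belong $13$ variables, namely $e$ and those with index $v$ or $v'$. Let $\Omega_f$ be the set of the six proper classical colourings of $f$, with the uniform measure. Substituting the indicator functions of the colours in \eqref{eq:subst} turns each variable $\alpha$ of $f$ into a unimodular function $\hat\alpha$ on $\Omega_f$. These functions satisfy
\begin{equation}\label{eq:rel}
(1+i)\hat e+(1-i)\hat s_{v,a}=2\hat y_{v,a},\qquad \hat e+\hat s_{v,1}+\hat s_{v,2}+\hat s_{v,3}=0 .
\end{equation}

Our system has $n=13m$ levels, one for each pair $j=(f,\alpha)$ of an edge and one of its variables. Levels with the same edge form a \emph{row}, and levels with the same variable form a \emph{column}. For $j\neq k$, write $j\sim k$ if $j$ and $k$ lie in the same row, and $j\approx k$ if they lie in the same column. These two cases exclude each other. Let $m_j\ge2$ be the size of the column of $j$.

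Let $J^{\rm row}$ be the matrix with entry $1$ at every pair of levels in the same row, including the diagonal, and $0$ elsewhere. Define $J^{\rm col}$ likewise. Let $G$ be the matrix with entry $\mathbb{E}(\hat\alpha\,\overline{\hat\alpha'})$ at the pair $(f,\alpha),(f,\alpha')$, and $0$ between different rows. All three matrices are positive semidefinite, with unit diagonal and entries in $\mathbb{Q}(i)$. Fix a diagonal state $\mu$ with $\mu_j\ge1/(2n)$ for all $j$, and define
\begin{equation}\label{eq:states}
\rho_\Gamma=\tfrac12\mu^{1/2}(J^{\rm row}+J^{\rm col})\mu^{1/2},\qquad \sigma_\Gamma=\tfrac12\mu^{1/2}(G+J^{\rm col})\mu^{1/2}.
\end{equation}
These are states with diagonal $\mu$.

\begin{lemma}\label{lem:complete}
If $\delta(\Gamma)=0$, then $\sigma_\Gamma=B\circ\rho_\Gamma$ for some $B\in\cF_n$.
\end{lemma}

\begin{proof}
Choose a sequence of colourings along which $\tau(P^v_aP^{v'}_a)\to0$ for all edges and colours. Replace each colouring by the direct sum of its six images under permutations of the colours. Then $\tau(P^v_a)=1/3$. Moreover, on each edge the numbers $\tau(P^v_aP^{v'}_b)$ have sum $1$ and depend only on whether $a=b$. They therefore tend to $0$ for $a=b$, and to $1/6$ for $a\ne b$. These are the corresponding probabilities on $\Omega_f$.

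For $j=(f,\alpha)$, let $u_j$ be the unitary assigned to $\alpha$ by \eqref{eq:subst}. Then $\tau(u_ju_k^*)=1$ for $j\approx k$. By linearity, $\tau(u_ju_k^*)\to G_{jk}$ for $j\sim k$. Take for $B$ a limit point of the matrices $(\tau(u_ju_k^*))$.
\end{proof}

For a self-adjoint $n\times n$ matrix $C$ with entries of modulus at most $1$, define the \emph{defect}
\[ \Delta(C)=\frac1n\sum_{j\sim k}|C_{jk}-G_{jk}|+\frac1n\sum_{j\approx k}\frac{1-\mathrm{Re}\,C_{jk}}{m_j}, \]
where both sums run over ordered pairs. All terms are non-negative. For fixed $j$, the weights $1$ and $1/m_j$ occurring in the two sums add up to at most $13$. Hence
\begin{equation}\label{eq:pert}
|C_{jk}-C'_{jk}|\le a_j+a_k\ \text{ for all }j,k\quad\Longrightarrow\quad\Delta(C')\le\Delta(C)+\frac{26}n\sum_ja_j .
\end{equation}

\begin{lemma}\label{lem:witness}
If $C$ is as above and $\sigma'$ is a matrix with $\sigma'_{jk}=C_{jk}(\rho_\Gamma)_{jk}$ for $j\ne k$, then $\Delta(C)\le52\,\|\sigma'-\sigma_\Gamma\|_1$.
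\end{lemma}

\begin{proof}
Define a matrix $W$ as follows. For $j\sim k$, choose $W_{kj}$ of modulus $1$ with $W_{kj}(G_{jk}-C_{jk})=|G_{jk}-C_{jk}|$. For $j\approx k$, put $W_{kj}=1/m_j$. All other entries are $0$. The absolute values in each row and each column of $W$ add up to at most $13$, so $\|W\|\le13$. By \eqref{eq:states},
\[ \frac n2\,\Delta(C)=\Tr\big(\mu^{-1/2}W\mu^{-1/2}(\sigma_\Gamma-\sigma')\big)\le26n\,\|\sigma_\Gamma-\sigma'\|_1 . \qedhere\]
\end{proof}

\begin{lemma}\label{lem:round}
There is an absolute constant $L$ such that for all contractions $x_1,\dots,x_n$ in a tracial algebra,
\[ \delta(\Gamma)\le L\,\Delta\big((\tau(x_jx_k^*))_{j,k}\big)^{1/8}. \]
\end{lemma}

\begin{proof}
Write $\Delta$ for the defect in the statement. We may assume that $\Delta\le1$. All constants implicit in $O(\cdot)$ below are absolute.

We first find one unitary for each variable. Fix a variable $\alpha$ whose column has size $p\ge2$, and let $j,k$ range over this column. Put $d_{jk}=1-\mathrm{Re}\,\tau(x_jx_k^*)\ge0$. Since $2d_{jk}-d_{jj}-d_{kk}=\|x_j-x_k\|_2^2\ge0$, we have $\sum_jd_{jj}\le\sum_{j\ne k}d_{jk}$. The mean $\bar x=p^{-1}\sum_jx_j$ is a contraction, and
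\[ 1-\|\bar x\|_2^2=p^{-2}\sum_{j,k}d_{jk}\le2p^{-2}\sum_{j\neq k}d_{jk}. \]
Write $\bar x=u_\alpha|\bar x|$ with $u_\alpha$ unitary. Then
\[ \sum_j\|x_j-u_\alpha\|_2^2\le2p\,(1-\tau(|\bar x|))\le2p\,(1-\|\bar x\|_2^2)\le\frac4p\sum_{j\ne k}d_{jk}. \]
Summing over the columns gives $n^{-1}\sum_{j=(f,\alpha)}\|x_j-u_\alpha\|_2^2\le4\Delta$.

For an edge $f$, let $\epsilon_f\le2$ be the maximum of $|\tau(u_\alpha u_{\alpha'}^*)-\mathbb{E}(\hat\alpha\overline{\hat\alpha'})|$ over the variables $\alpha,\alpha'$ of $f$. We have
\[ \epsilon_f\le\sum_{j\sim k}|\tau(x_jx_k^*)-G_{jk}|+\sum_{j=(f,\alpha)}\|x_j-u_\alpha\|_2, \]
with both sums restricted to the row of $f$. Therefore
\begin{equation}\label{eq:eps}
\frac1m\sum_f\epsilon_f\le13\Delta+26\sqrt\Delta\le39\sqrt\Delta .
\end{equation}
Multiplying all $u_\alpha$ on the right by $u_e^*$ does not change $\epsilon_f$, so we may assume that $u_e=1$.

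Next we construct a colouring. For a vertex $v$, let $p^v_a$ be the spectral projection of $u_{s_{v,a}}$ for the half-plane $\{\mathrm{Re}\,z\ge0\}$. Put $h^v=(1-p^v_1)p^v_2(1-p^v_1)$, and define
\[ P^v_1=p^v_1,\qquad P^v_2=1_{[1/2,1]}(h^v),\qquad P^v_3=1-P^v_1-P^v_2 . \]
Since $P^v_2\le1-P^v_1$, this is a colouring of $\Gamma$.

Fix an edge $f=vv'$ and write $\epsilon=\epsilon_f$. By the definition of $\epsilon$, each relation in \eqref{eq:rel} holds for the unitaries $u_\alpha$ up to an error $O(\epsilon^{1/2})$ in the $2$-norm. Let $s=u_{s_{v,a}}$ and $z=((1+i)+(1-i)s)/2$. By the first relation, $z$ is within $O(\epsilon^{1/2})$ of a unitary. Since $\|z\|\le\sqrt2$ and $z^*z-1=(s-s^*)/(2i)$, it follows that $\|s-s^*\|_2=O(\epsilon^{1/2})$. By functional calculus,
\[ \|s-(2p^v_a-1)\|_2\le2^{-1/2}\|s-s^*\|_2=O(\epsilon^{1/2}). \]
The same holds at $v'$. Thus the inner products of the six projections $p^v_a,p^{v'}_a$ agree, up to $O(\epsilon^{1/2})$, with those of the corresponding indicator functions on $\Omega_f$. Using also the second relation in \eqref{eq:rel}, we find that
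\[ \tau(p^v_ap^{v'}_a),\qquad \|p^v_1p^v_2\|_2^2=\tau(p^v_1p^v_2),\qquad\|p^v_1+p^v_2+p^v_3-1\|_2 \]
are all $O(\epsilon^{1/2})$. Now $\|h^v-p^v_2\|_2\le2\|p^v_1p^v_2\|_2=O(\epsilon^{1/4})$, and
\[ \|h^v-P^v_2\|_2\le2\|h^v-(h^v)^2\|_2\le6\|h^v-p^v_2\|_2 . \]
Hence $\|P^v_a-p^v_a\|_2=O(\epsilon^{1/4})$ for $a=1,2,3$, and likewise at $v'$. We conclude that $\sum_a\tau(P^v_aP^{v'}_a)=O(\epsilon_f^{1/4})$. The lemma follows by averaging over $f$, using \eqref{eq:eps} and the concavity of $t\mapsto t^{1/4}$.
\end{proof}

\begin{prop}\label{prop:sound}
There is an absolute constant $L'$ with the following property. Let $H$ be non-resonant, with $\gamma\ge1/(2n)$, and take $\mu=\gamma$ in \eqref{eq:states}. If an assisted process spends work $w$ on $\rho_\Gamma$ and has output $\sigma'$, then $w\geq 0$ and
\[ \delta(\Gamma)\le L'\big(\|\sigma'-\sigma_\Gamma\|_1+\sqrt w\big)^{1/8}. \]
\end{prop}

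\begin{proof}
Let $C$, $x_j$, $Z$ and $\kappa_j$ be as in Proposition \ref{prop:trace}. Put $C''_{jk}=\tau(x_jx_k^*)$ and $C'=ZC''$. By item (3) of that proposition, $|C'_{jk}|\le1$. By item (1), $w\ge0$ and $n^{-1}\sum_j\kappa_j\le\sqrt{2w}$. Item (2), together with \eqref{eq:pert} and Lemmas \ref{lem:damp} and \ref{lem:witness}, then gives
\[ \Delta(C')\le52\,\|\sigma'-\sigma_\Gamma\|_1+26\sqrt{2w}. \]
By item (3), $Z-1\le1-\mathrm{Re}\,C'_{jk}$ for all $j,k$. Since $n^{-1}\sum_{j\approx k}1/m_j\ge1/2$, it follows that $Z-1\le2\Delta(C')$. As $|C'_{jk}-C''_{jk}|\le Z-1$, another application of \eqref{eq:pert} yields $\Delta(C'')\le27\Delta(C')$. Now apply Lemma \ref{lem:round}.
\end{proof}

\section{Undecidability of the conversion problem}

We shall use the following form of $\mathrm{MIP}^*=\mathrm{RE}$, which says that the $3$-colouring game is RE-hard with a constant gap. In \cite{CM} the edges carry a rational probability distribution, which we replace by multiplicities.

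\begin{theorem}[Culf--Mastel \cite{CM}, building on \cite{MIP}]\label{thm:CM}
There exist a constant $\delta_0>0$ and an algorithm which assigns to every Turing machine $M$ a graph $\Gamma_M$, such that $\delta(\Gamma_M)=0$ if $M$ halts, and $\delta(\Gamma_M)\ge\delta_0$ otherwise.
\end{theorem}

By an \emph{instance} we mean a triple $(\gamma,\rho,\sigma)$ of states on some $\C^n$, with entries in $\mathbb{Q}(i)$, where $\gamma$ is diagonal and invertible. Its Hamiltonian is $H=-\beta^{-1}\log\gamma$.

\begin{theorem}\label{thm:main}
There exist a constant $c>0$ and an algorithm which assigns to every Turing machine $M$ an instance $(\gamma,\rho,\sigma)$ with the following properties.
\begin{enumerate}
\item If $M$ halts, then $\sigma\in\cT_H(\rho)$.
\item If $M$ does not halt, then every assisted process which spends work at most $c$ on $\rho$ has an output $\sigma'$ with $\|\sigma'-\sigma\|_1>c$.
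\end{enumerate}
In particular, no algorithm distinguishes between the two cases in \eqref{eq:gap}.
\end{theorem}

\begin{proof}
Fix a rational $c\in(0,1)$ with $L'(3c+\sqrt c)^{1/8}<\delta_0$. Given $M$, compute $\Gamma=\Gamma_M$, and number the levels of Section 4 by $j=1,\dots,n$. Choose a rational $\lambda\in(0,1)$ with $\lambda^{2^{n+1}}\ge1/2$, and let $\gamma_j$ be proportional to $\lambda^{2^{j+1}}$. Then $\gamma\ge1/(2n)$, and all the numbers $\sqrt{\gamma_j\gamma_k}$ are rational. The differences $2^j-2^k$, $j\ne k$, are pairwise distinct, so $H$ is non-resonant. Take $\mu=\gamma$ in \eqref{eq:states}, and put
\[ \rho=\rho_\Gamma,\qquad\sigma=(1-c)\sigma_\Gamma+c\gamma . \]

(1). If $M$ halts, then $\sigma_\Gamma=B\circ\rho$ with $B\in\cF_n$, by Lemma \ref{lem:complete}. Hence $\sigma=((1-c)B+c1_n)\circ\rho$. This state lies in $\cT_H(\rho)$ by Lemma \ref{lem:K} (2) and Theorem \ref{thm:F} (1).

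(2). Suppose that some assisted process has $w\le c$ and $\|\sigma'-\sigma\|_1\le c$. Then $\|\sigma'-\sigma_\Gamma\|_1\le3c$, and Proposition \ref{prop:sound} gives $\delta(\Gamma)<\delta_0$. Thus $M$ halts.
\end{proof}

\begin{cor}\label{cor:main}
Let $c$ be as above. The following hold:
\begin{enumerate}
\item The set of instances with $\sigma\in\cT_H(\rho)$ is recursively enumerable and many-one equivalent to the halting problem. It is also undecidable whether $\sigma$ lies in the closure of $\cT_H(\rho)$, and whether $\sigma$ is a limit of outputs obtained from $\rho$ with incoherent catalysts.
\item There is no computable function $d$ such that, for every instance on $\C^n$ with $\sigma\in\cT_H(\rho)$, some bath of dimension at most $d(n)$ brings $\rho$ within distance $c$ of $\sigma$.
\item There is no uniformly computable sequence of real functions $\Phi_k(\gamma,\rho)$, $k\ge1$, such that for all instances,
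\[ \sigma\in\overline{\cT_H(\rho)}\quad\Longleftrightarrow\quad\Phi_k(\gamma,\sigma)\le\Phi_k(\gamma,\rho)\ \text{ for all }k. \]
The same is true for conversion with incoherent catalysts.
\item Every decidable set of instances which contains all those with $\sigma\in\cT_H(\rho)$ also contains one where $\sigma$ has distance at least $c$ from $\cT_H(\rho)$.
\end{enumerate}
\end{cor}

\begin{proof}
Fix an instance, a bath dimension and a rational $\eta\ge0$. Whether some thermal operation with a bath of this dimension brings $\rho$ within distance $\eta$ of $\sigma$ is a first-order question over the reals, in the unknowns $\gamma_R$ and $U$. It is therefore decidable, by Tarski's theorem. Taking $\eta=0$ gives the enumerability in (1), and the rest of (1) follows from Theorem \ref{thm:main}.

If a function $d$ as in (2) existed, then taking $\eta=c$ would decide the halting problem.

Given a sequence as in (3), the machine $M$ would fail to halt exactly when $\Phi_k(\gamma,\sigma)>\Phi_k(\gamma,\rho)$ for some $k$. Such a strict inequality can be verified in finite time. The non-halting machines would then be recursively enumerable, which is false.

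A decidable set violating (4) would contain the instance of $M$ exactly when $M$ halts.
\end{proof}

The special choice of $\gamma$ was needed only in order to control catalysts and batteries. For thermal operations alone, a single familiar system suffices.

\begin{cor}
Consider a harmonic oscillator with any fixed frequency, at any fixed positive temperature. No algorithm distinguishes between the two cases in \eqref{eq:gap}, for states $\rho,\sigma$ which have entries in $\mathbb{Q}(i)$ and are supported on finitely many energy levels. Here $c>0$ is a constant independent of the frequency and the temperature.
\end{cor}

\begin{proof}
Identify the level $j$ of Section 4 with the level $2^j$ of the oscillator, and take $\mu=1_n/n$. Put $\rho=\rho_\Gamma$ and $\sigma=(1-c)\sigma_\Gamma+c\mu$, where $\Gamma=\Gamma_M$ and $c\in(0,1)$ is a rational number with $L(156c)^{1/8}<\delta_0$. If $M$ halts, then $\sigma\in\cT_H(\rho)$ as before, the unitary acting trivially on the unoccupied levels.

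Conversely, suppose that a thermal operation has output $\sigma'$ with $\|\sigma'-\sigma\|_1\le c$. The proof of Lemma \ref{lem:damp} applies to the entries of $\sigma'$ between occupied levels, since only differences of occupied levels enter it. As in the proof of Theorem \ref{thm:F} (2), we have $C_{jk}=\tau(u_ju_k^*)$ for contractions $u_j$ in a tracial algebra. Apply Lemma \ref{lem:witness} to the compression of $\sigma'$ to the occupied levels, and then Lemma \ref{lem:round}. This gives $\delta(\Gamma)\le L(156c)^{1/8}<\delta_0$, so $M$ halts.
\end{proof}

\begin{rem}
The number of occupied levels in our instances grows with the machine $M$, and we make no claim about a fixed finite dimension. Nor do we treat catalysts with coherence between energy levels. When these may become correlated with the system, the criterion of \cite{ST} shows that the situation is quite different.
\end{rem}

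\end{document}
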